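\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\usepackage[round]{natbib}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{assumption}{Assumption}[section]
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\dd}{\,{\sf d}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator*{\argmax}{argmax}

\begin{document}

\title{\LARGE Limit distributions of nonparametric MLEs in Gaussian mixtures}
\author{Claude}
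\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The nonparametric maximum likelihood estimator (MLE) of a Gaussian location mixture is a standard tool of empirical Bayes analysis. Its global convergence rates are well understood, but the limit distribution of the fitted density and posterior mean has remained an open problem. We solve it for mixing distributions that are spread over finitely many bounded intervals. With $m=\log n/\log\log n$, the fitted density and posterior mean at a point are asymptotically normal, with no bias term and with explicit variances of order $m^{1/2}/n$ and $m^{3/2}/n$. This gives confidence intervals centered at the MLE, which needs no constraint or tuning. Moments and other smooth functionals of the estimated mixing distribution are asymptotically normal at the root-$n$ rate. The proofs rest on the super-exponential polynomial approximation of Gaussian convolutions, used by \citet{HMS} to study Gaussian-smoothed optimal transport. We show that it makes the MLE act, at each fixed point, as a linear projection of dimension about $m$.
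\end{abstract}

\section{Introduction}\label{sec:intro}

Write $\phi$ for the standard normal density, and suppose that $X_1,\ldots,X_n$ are drawn independently from the {\it Gaussian mixture density}
\begin{align}\label{eq:model}
h(x)=h_Q(x):=\int\phi(x-\theta)\dd Q(\theta),
\end{align}
whose {\it mixing distribution} $Q$ is unknown. The nonparametric MLE of \citet{KW} is
\begin{align}\label{eq:MLE}
\hat Q:=\argmax_{Q'\text{ on }\R}\ \sum_{i=1}^n\log h_{Q'}(X_i).
\end{align}
In empirical Bayes analysis it is used to estimate the density $h$ and the posterior mean $\delta(x):=\E[\theta\,|\,X=x]=x+h'(x)/h(x)$. The estimates are $\hat h:=h_{\hat Q}$ and $\hat\delta(x):=x+\hat h'(x)/\hat h(x)$.

The global accuracy of these estimates has been studied in depth. Nearly parametric Hellinger rates are due to \citet{GV} and \citet{Zhang}, and regret bounds for $\hat\delta$ to \citet{JZ}. Recent work has sharpened the logarithmic factors: see \citet{HM} and \citet{WL} for the Hellinger risk, and \citet{CW} for the regret. For finitely supported $Q$, \citet{ZV} obtain parametric rates.

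Inference needs a limit distribution, and here much less is known. \citet{LT} proved asymptotic normality of the fitted probabilities in Poisson mixtures, where each probability can be estimated at the root-$n$ rate. \citet{vdG} gave general sufficient conditions for the normality of root-$n$ estimable linear functionals in mixture models. Neither approach reaches $\hat h(x)$ or $\hat\delta(x)$ in \eqref{eq:model}, whose rates are slower. The confidence intervals of \citet{IW} for $\delta(x)$ are built by other means, from worst-case bounds over sets of priors. To our knowledge, no limit law for $\hat h(x)$ or $\hat\delta(x)$ has been established for any $Q$ with infinite support.

Our starting point comes from a different problem. \citet{HMS} observed that a Gaussian-convolved function is approximated on a bounded interval by degree-$k$ polynomials with error $(C/\sqrt k)^k$. They used this to prove polynomial rates for mixture MLEs in discrete exponential families, under the Gaussian-smoothed optimal transport distance. We use another feature of the same bound: each extra degree gains a factor that tends to zero. The error therefore crosses the noise level $n^{-1/2}$ abruptly, at a degree close to
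\[
m:=\frac{\log n}{\log\log n}.
\]
Below this degree the MLE fits the data freely. Above it, the model leaves the MLE very little room.

Turning this picture into a proof, we show that if $Q$ is spread over finitely many bounded intervals (Assumption \ref{ass}), then for every fixed $x$,
\begin{align}\label{eq:main}
\frac{\sqrt n}{m^{1/4}}\big\{\hat h(x)-h(x)\big\}\Rightarrow N\Big(0,\frac{h(x)}{\pi}\Big),\qquad
\frac{\sqrt n}{m^{3/4}}\big\{\hat\delta(x)-\delta(x)\big\}\Rightarrow N\Big(0,\frac{1}{3\pi h(x)}\Big).
\end{align}
The estimator is the unconstrained one in \eqref{eq:MLE}, and it uses no knowledge of the support of $Q$.

The main difficulty is that $\hat Q$ may place atoms outside that support. They produce a nonlinear error term, and the bound we obtain on its $L^2$ norm exceeds the pointwise fluctuation in \eqref{eq:main}. We control it through a delocalization inequality (Lemma \ref{lem:deloc}), which shows that this term is spread too thinly to matter at any fixed point.

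\vspace{0.2cm}
\noindent{\bf Notation.} $P$ is the law of $X_1$, $P_n$ is the empirical measure, and $Ps=\int s\dd P$. We abbreviate ``with probability tending to one'' as w.h.p. The squared Hellinger distance is $d_H^2(f_1,f_2)=\int(\sqrt{f_1}-\sqrt{f_2})^2$. We write $\cP_N$ for the polynomials of degree at most $N$, $\partial$ for differentiation in $y$, and $\|\cdot\|_\phi$ for the norm of $L^2(\phi)$. The space $H^1(\phi)$ consists of those $U$ with $U,U'\in L^2(\phi)$. The monic Hermite polynomials $H_j$ satisfy $\|H_j\|_\phi^2=j!$ and $\cN H_j=jH_j$, where $\cN:=y\partial-\partial^2$. Positive constants $C,c,K_0$ may change from line to line. They depend only on the quantities in Assumption \ref{ass} and on the fixed points or functions under discussion.

\vspace{0.2cm}
\noindent{\bf Paper organization.} Section \ref{sec:prelim} records basic facts about the MLE and sets up a Hilbert space. Section \ref{sec:main} states the limit theorems and the two lemmas behind them. The theorems are proved in Section \ref{sec:proof} and all lemmas in Section \ref{sec:aux}.

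\section{Preliminaries}\label{sec:prelim}

\subsection{Nonparametric mixture MLEs}

The following condition is in force throughout.

\begin{assumption}\label{ass}
The support $\Theta$ of $Q$ is a finite union of nondegenerate compact intervals. There are $c_0,\gamma>0$ such that $Q([\theta-t,\theta+t])\ge c_0t^\gamma$ for all $\theta\in\Theta$ and $t\in(0,1]$.
\end{assumption}

\begin{remark}
No smoothness or upper bound on $Q$ is required. The condition holds for uniform, beta and truncated normal distributions, and for their finite mixtures. It still holds after mixing in any distribution on $\Theta$, for example a point mass at a null value.
\end{remark}

We use two known facts. First, $\hat Q$ exists, its atoms lie in $[\min_iX_i,\max_iX_i]$, and
\begin{align}\label{eq:KKT}
D(\theta):=1-P_n\{\phi(\cdot-\theta)/\hat h\}\ge0\ \text{ for all }\theta\in\R,\qquad D=0\ \text{ at the atoms of }\hat Q
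\end{align}
\citep{Lindsay}. Second, if $Q$ is subgaussian, then w.h.p.\ $\hat Q$ has at most $C\log n$ atoms \citep[Theorem 1]{PW}. The next lemma collects the rough bounds that we need. Part (b) is of the type proved by \citet{GV} and \citet{Zhang}.

\begin{lemma}\label{lem:rough}
The following hold w.h.p.
\begin{itemize}
\item[(a)] All observations and all atoms of $\hat Q$ lie in $[-2\sqrt{\log n},2\sqrt{\log n}]$.
\item[(b)] $d_H^2(\hat h,h)+P_n\log(\hat h/h)\le C(\log n)^2/n$.
\item[(c)] $\max_{\theta\in\Theta}D(\theta)\le C(\log n)^{2\gamma+2}/n$.
\end{itemize}
\end{lemma}

\subsection{A Hilbert space of exponential sums}

The MLE is translation equivariant, so we may assume that the convex hull of $\Theta$ is $[-M,M]$. Put
\[
e_\theta(y):=e^{\theta y-\theta^2/2}=\sum_{j\ge0}\frac{\theta^jH_j(y)}{j!},\qquad u_Q:=\frac h\phi=\int e_\theta\dd Q,\qquad w:=\frac{\phi^2}{h}.
\]
Unless stated otherwise, $\ip{\cdot}{\cdot}$, $\|\cdot\|$, distances and projections refer to $L^2(w)$. Since $Q$ has mass on both sides of zero, $u_Q\ge c$, and hence $\|\cdot\|\le C\|\cdot\|_\phi$. The potential $W:=-\log w$ satisfies
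\begin{align}\label{eq:W}
W'(y)=y+\delta(y),\qquad |\delta|\le M,\qquad 1\le W''\le1+M^2,
\end{align}
because $\delta'$ is the posterior variance.

For a multiset $T$ of $K$ points in $[-M,M]$, let $\omega_T(\theta):=\prod_{t\in T}(\theta-t)$ and $V_T:=\ker\omega_T(\partial)$. The space $V_T$ is invariant under $\partial$. It is the span of $\{e_t:t\in T\}$ when the points are distinct, and it is $\cP_{K-1}$ when they all equal zero. Let $\Pi_T$ be the projection onto $V_T$, and let
\[
\rho^T_\theta:=e_\theta-\Pi_Te_\theta .
\]
Finally, define the estimation error, the noise and the gradient of the log-likelihood by
\[
g:=\frac{\hat h-h}{\phi},\qquad Z(u):=(P_n-P)\frac{u\phi}{h},\qquad L(u):=P_n\frac{u\phi}{\hat h}-\int u\phi .
\]
Then $L(e_\theta)=-D(\theta)$ and $\E Z(u)^2\le\|u\|^2/n$. For a deterministic subspace $\cS$, let $\|Z\|_{\cS}$ be the supremum of $Z$ over its unit ball. Expanding in an orthonormal basis gives
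\begin{align}\label{eq:chi}
\E\|Z\|_{\cS}^2\le\dim(\cS)/n .
\end{align}

\section{Main results}\label{sec:main}

Let $S_n(t):=\sin(\sqrt m\,t)/(\pi t)$ be the sinc kernel with frequency cutoff $\sqrt m$.

\begin{theorem}\label{thm:main}
Under Assumption \ref{ass}, for every fixed $x\in\R$ and $l\in\{0,1\}$,
\begin{align}\label{eq:linear}
\hat h^{(l)}(x)-h^{(l)}(x)=(P_n-P)S_n^{(l)}(x-\cdot)+o_P\big(m^{l/2+1/4}n^{-1/2}\big).
\end{align}
Moreover, for distinct $x_1,\ldots,x_d$, the $2d$ random variables
\[
\Big\{\frac{(2l+1)\pi n}{m^{l+1/2}\,h(x_i)}\Big\}^{1/2}\big\{\hat h^{(l)}(x_i)-h^{(l)}(x_i)\big\},\qquad l\in\{0,1\},\ 1\le i\le d,
\]
converge jointly in distribution to independent standard normals.
\end{theorem}

\begin{corollary}\label{cor:mean}
Under Assumption \ref{ass}, for every fixed $x\in\R$,
\[
\Big\{\frac{3\pi n\,\hat h(x)}{m^{3/2}}\Big\}^{1/2}\big\{\hat\delta(x)-\delta(x)\big\}\Rightarrow N(0,1).
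\]
Thus, with $z_\alpha$ the upper $\alpha/2$ normal quantile, the interval $\hat\delta(x)\pm z_\alpha m^{3/4}\{3\pi n\hat h(x)\}^{-1/2}$ covers $\delta(x)$ with probability tending to $1-\alpha$.
\end{corollary}

The same analysis applies to smooth functionals of $\hat Q$.

\begin{theorem}\label{thm:smooth}
Let $s$ be locally absolutely continuous with $|s'(y)|\le C(1+|y|)^C$, and let $\psi:=s*\phi$. Under Assumption \ref{ass}, $\int\psi\dd\hat Q=P_ns+o_P(n^{-1/2})$. In particular,
\[
\sqrt n\int\psi\dd(\hat Q-Q)\Rightarrow N\big(0,\Var s(X_1)\big).
\]
\end{theorem}

Taking $s=H_j$ gives the $j$th moment of $\hat Q$. The theorem also covers every Lipschitz function convolved with a Gaussian density of variance at least one.

\begin{remark}
By \eqref{eq:linear}, the MLE has the random fluctuation of a sinc kernel estimator, but not its bias. At cutoff $\sqrt m$ that bias can be as large as $e^{-m/2-o(m)}=n^{-o(1)}$. The sinc estimator needs a cutoff of order $\sqrt{\log n}$ to remove it (cf.\ \citealp{Kim}), and this multiplies the variance by a factor of order $(\log\log n)^{l+1/2}$.
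\end{remark}

\begin{remark}
The proofs use $Q$ only through $\Theta$, $c_0$ and $\gamma$. Hence the coverage in Corollary \ref{cor:mean} is uniform over all $Q$ that share them. The results are nevertheless first-order statements. The dimension that appears in the proof is $m\{1+O(\log\log m/\log m)\}$, so the variance formula may be inaccurate at moderate $n$. We do not treat mixing distributions with unbounded support, or multivariate mixtures.
\end{remark}

We now outline the proof. The first ingredient is a two-sided form of the approximation bound of \citet{HMS}, for the Gaussian kernel itself.

\begin{lemma}[Approximation of the Gaussian kernel]\label{lem:key}
Let $T$ be a multiset of $K$ points in $[-M,M]$.
\begin{itemize}
\item[(a)] For all $\theta\in\R$, $\|\rho_\theta^T\|\ge e^{-2M\sqrt K}|\omega_T(\theta)|/\sqrt{K!}$.
\item[(b)] If $K\ge K_0$ and $|\theta|\le\sqrt K-1$, then $\|\rho_\theta^T\|\le e^{C\sqrt K}|\omega_T(\theta)|/\sqrt{K!}$.
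\item[(c)] Let $K\ge K_0$ and $N_\pm:=\lfloor K\pm K^{0.6}\rfloor$. Every $p\in\cP_{N_-}$ satisfies $\dist(p,V_T)\le e^{-\sqrt K}\|p\|$. For every $v\in V_T$ there is $p\in\cP_{N_+}$ with $\|v-p\|+\|v'-p'\|\le e^{-\sqrt K}\|v\|$.
\end{itemize}
\end{lemma}

We choose $T\subset\Theta$ so that $\max_\Theta\|\rho_\theta^T\|$ lies just above the noise level. By the lemma, $T$ has about $m$ points. Since $D$ almost vanishes on $\Theta$, the likelihood equations almost hold in every direction of $V_T$, so $\Pi_Tg$ is linear in the data. Each further point reduces the approximation error by a factor of order $m^{-1/2}$. After boundedly many of them, the only part of $g$ that still matters is a positive combination of residuals $\rho_\theta$, coming from atoms outside $\Theta$. We show that its norm is $O_P(m^{0.42}n^{-1/2})$. The second ingredient converts this into a smaller pointwise bound.

\begin{lemma}[Delocalization]\label{lem:deloc}
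Let $T$ consist of $K\ge K_0$ distinct points in $[-M,M]$. Let $\nu$ be a finitely supported positive measure on $[-A,A]$ such that $\ip{\rho^T_\theta}{\rho^T_{\theta'}}\ge0$ for all $\theta,\theta'$ in its support. Then, for fixed $x$, the function $R:=\int\rho_\theta^T\dd\nu(\theta)$ satisfies
\[
|R(x)|\le CK^{-0.24}\|R\|,\qquad|R'(x)|\le C\big(AK^{-0.24}+K^{1/4}\big)\|R\|.
\]
\end{lemma}

The nonlinear part of $\hat h(x)$ is therefore $O_P(m^{0.19}n^{-1/2})$, while the linear part has order $m^{1/4}n^{-1/2}$.

\section{Proofs}\label{sec:proof}

Throughout, $n$ is large. Recall that $\log n=(1+o(1))m\log m$, and put
\[
\Lambda:=\sqrt m\,(\log m)^{1/3},\qquad g_2:=\int_{|\theta|>\Lambda}e_\theta\dd\hat Q,\qquad g_1:=g-g_2 .
\]
Let $\cU$ be the set of entire functions, real on $\R$, with $|u(z)|\le ne^{\Lambda|z|}$ for all complex $z$. Write $\|u\|_*:=\|u\|+n^{-5}$. The auxiliary lemmas used below are stated in Section \ref{sec:auxlem}.

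\subsection{A decomposition of the MLE}

\begin{proposition}\label{prop}
There is a deterministic set $T\subset\Theta$ of $K=(1+o(1))m$ points such that, with $r:=g_1-\Pi_Tg_1$, the following hold.
\begin{itemize}
\item[(a)] W.h.p., $\hat Q(|\theta|>\Lambda)\le n^{-1/2}e^{-\Lambda^2/10}$.
\item[(b)] W.h.p., $|\ip{v}{g_1}-Z(v)|\le3n^{-1/2}m^{-10}\|v\|$ for all $v\in V_T$.
\item[(c)] $\|r\|=O_P(m^{0.42}n^{-1/2})$.
\item[(d)] For fixed $x$ and $l\in\{0,1\}$, $r^{(l)}(x)=O_P(m^{l/2+0.19}n^{-1/2})$.
\end{itemize}
\end{proposition}

\begin{proof}
We work on the event where Lemmas \ref{lem:rough} and \ref{lem:lin} apply and $\hat Q$ has at most $C\log n$ atoms.

\medskip\noindent{\bf Step 1: choice of $T$.} Let $\tau:=n^{-1/2}(\log n)^{2\gamma+15}$. For a finite $T\subset\Theta$, let ${\rm vol}(T)$ be the square root of the Gram determinant of $\{e_t:t\in T\}$. It is a product of successive residual norms. By Lemma \ref{lem:key}(b), $\tau^{-|T|}{\rm vol}(T)\to0$ uniformly as $|T|\to\infty$, so by compactness this ratio has a maximizer $T$. (This is a penalized form of the maximal volume principle; cf.\ \citealp{GT}.) Neither adding nor removing a point increases the ratio. Hence
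\begin{align}\label{eq:fekete}
\max_{\theta\in\Theta}\|\rho_\theta^T\|\le\tau,\qquad\min_{t\in T}\dist(e_t,V_{T\setminus\{t\}})\ge\tau .
\end{align}
Let $K=|T|$. Chebyshev's bound for monic polynomials gives $\max_\Theta|\omega_T|\ge c^K$. So Lemma \ref{lem:key}(a) and the first inequality give $\tau\ge c^K/\sqrt{K!}$. Lemma \ref{lem:key}(b) and the second give $\tau\le C^K/\sqrt{(K-1)!}$. Thus $K\log K+O(K)=\log n$, and $K=(1+o(1))m$.

If $v=\sum_{t\in T}a_te_t$, then $|a_t|\le\|v\|/\tau$ by \eqref{eq:fekete}. Lemma \ref{lem:rough}(c) now yields
\begin{align}\label{eq:free}
|L(v)|\le\frac{K\|v\|}{\tau}\max_\Theta D\le n^{-1/2}m^{-10}\|v\|\qquad(v\in V_T).
\end{align}

Next add a bounded number of distinct points of $\Theta$ to $T$, obtaining $T^+$, and write $\rho^+_\theta:=\rho_\theta^{T^+}$. By Lemma \ref{lem:exp}(b) and $\log n\le m^2$, we can arrange that
\begin{align}\label{eq:plus}
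\tau_+:=\max_{\theta\in\Theta}\|\rho_\theta^+\|\le n^{-1/2}m^{-10}.
\end{align}
We also arrange that each interval of $\Theta$ contains an even number of points of $T^+$. Lemma \ref{lem:pos} then gives
\begin{align}\label{eq:pos}
\ip{\rho_\theta^+}{e_{\theta'}}=\ip{\rho_\theta^+}{\rho_{\theta'}^+}\ge0\qquad(\theta,\theta'\notin\Theta).
\end{align}

\medskip\noindent{\bf Step 2: remote atoms.} Let $j$ be the largest even integer not exceeding $\Lambda^2/9$, and let $u:=H_ju_Q/\sqrt{j!}$. Taylor expansion at zero gives $|H_j(z)|\le\sqrt{j!}\,e^{\sqrt j|z|}$, and $|u_Q(z)|\le e^{M|z|}$. So $u\in\cU$. Also $\|u\|\le e^{M\sqrt j}$ by Lemma \ref{lem:poly}(c), and $\ip ug=\int\theta^j\dd(\hat Q-Q)/\sqrt{j!}$. Lemma \ref{lem:lin}(b) therefore gives
\[
\hat Q(|\theta|>\Lambda)\le(M/\Lambda)^j+2\cdot3^{-j}e^{M\sqrt j}n^{-1/2}(\log n)^2 .
\]
The first term is at most $\exp(-c\Lambda^2\log m)$, and $\Lambda^2\log m/\log n\to\infty$. Since $(\log3)/9>1/10$, part (a) follows.

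Let $T'$ be any set of $(1+o(1))m$ points in $[-M,M]$ and let $v\in V_{T'}$. For $|\theta|\le2\sqrt{\log n}$, Lemma \ref{lem:exp}(c) shows that
\[
|\ip v{e_\theta}|\le C\int|v(y)|\phi(y-\theta)\dd y\le e^{Cm\sqrt{\log m}}\|v\|.
\]
As $m\sqrt{\log m}=o(\Lambda^2)$, part (a) implies
\begin{align}\label{eq:remote}
|\ip v{g_2}|\le n^{-1/2}e^{-m}\|v\|\qquad(v\in V_{T'}).
\end{align}

\medskip\noindent{\bf Step 3: the linear part.} Unit vectors of $V_T$ belong to $\cU$, by Lemma \ref{lem:exp}(c). Combining Lemma \ref{lem:lin}(c), \eqref{eq:free} and \eqref{eq:remote} proves part (b). By Lemma \ref{lem:lin}(b) it also follows that $\|\Pi_Tg_1\|\le2n^{-1/2}(\log n)^2$. Since $|g_1(z)|\le2e^{\Lambda|z|}$, we conclude that $r\in\cU$.

\medskip\noindent{\bf Step 4: the norm of the nonlinear part.} Write $r=r_0+R+I$, where
\[
r_0:=(\Pi_{T^+}-\Pi_T)g_1,\qquad R:=\int_{\theta\notin\Theta,\ |\theta|\le\Lambda}\rho_\theta^+\dd\hat Q,\qquad I:=\int_\Theta\rho_\theta^+\dd(\hat Q-Q).
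\]
Then $\|I\|\le2\tau_+$. Since $r_0$ is orthogonal to $R+I$, we have $\|r_0\|\le\|r\|$ and $\|R\|\le\|r\|+2\tau_+$.

By \eqref{eq:pos}, $\ip R{g_2}\ge0$. Applying \eqref{eq:remote} to $r_0$, and to each $\rho_\theta^+$ with $\theta\in\Theta$, we obtain
\[
\ip r{g_2}\ge-n^{-1/2}e^{-m}(\|r\|+2\tau_+).
\]
By \eqref{eq:KKT}, $L(g_1)=\int D\dd Q\ge0$. Hence \eqref{eq:free} and Step 3 give $-L(r)\le L(\Pi_Tg_1)\le1/(2n)$. Now $\|r\|^2=\ip rg-\ip r{g_2}$, so Lemma \ref{lem:lin}(c) yields the basic inequality
\begin{align}\label{eq:basic}
\|r\|^2\le Z(r)+n^{-1/2}\|r\|+n^{-1}.
\end{align}
With Lemma \ref{lem:lin}(b), this gives the preliminary bound $\|r\|\le2n^{-1/2}(\log n)^2$.

To improve it, let $a_i$ be the masses of the atoms $\theta_i$ that enter $R$. By \eqref{eq:pos}, $\sum_ia_i^2\|\rho_{\theta_i}^+\|^2\le\|R\|^2$. There are at most $C\log n$ such atoms, so
\[
\sum_ia_i\|\rho_{\theta_i}^+\|\le n^{-1/2}(\log n)^3 .
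\]
Apply Lemma \ref{lem:dim} to $T^+$, and add to the resulting subspace the orthogonal complement of $V_T$ in $V_{T^+}$. This gives a deterministic subspace $\cS_1$ of dimension $O(m^{0.84})$ with $\dist(r,\cS_1)\le3n^{-1/2}m^{-10}$.

Let $p\in\cP_{N_1}$ approximate $r$ as in Lemma \ref{lem:lin}(a), and let $\cS_2$ be the projection of $\cS_1$ onto $\cP_{N_1}$. Then $\dist(p,\cS_2)\le\dist(p,\cS_1)\le4n^{-1/2}m^{-10}$. By \eqref{eq:chi} and $N_1\le\log n$,
\[
Z(r)\le\|Z\|_{\cS_2}\|p\|+\|Z\|_{\cP_{N_1}}\dist(p,\cS_2)+Cn^{-10}=O_P(m^{0.42}n^{-1/2})\|r\|+O_P(n^{-1}).
\]
Substituting this into \eqref{eq:basic} proves part (c).

\medskip\noindent{\bf Step 5: the nonlinear part at a point.} By \eqref{eq:pos}, Lemma \ref{lem:deloc} applies to $R$ with $A=\Lambda$, and it gives $|R^{(l)}(x)|\le Cm^{l/2-0.23}\|R\|$. It also applies whenever $\nu$ is a point mass in $\Theta$. This gives $|I^{(l)}(x)|\le Cm^{l/2}\tau_+$. Finally, $r_0$ is a combination of boundedly many orthonormal functions $\rho_t^{T'}/\|\rho_t^{T'}\|$, obtained by adding the points of $T^+\setminus T$ one at a time. Hence $|r_0^{(l)}(x)|\le Cm^{l/2-0.23}\|r\|$. Part (d) now follows from part (c).
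\end{proof}

\subsection{Proof of Theorem \ref{thm:main} and Corollary \ref{cor:mean}}

\begin{proof}
Let $k_{x,l}\in V_T$ represent the functional $v\mapsto v^{(l)}(x)$ on $V_T$. By Lemma \ref{lem:exp}(c), $\|k_{x,l}\|\le Cm^{l/2+1/4}$. Parts (b) and (d) of Proposition \ref{prop} give
\[
g_1^{(l)}(x)=\ip{k_{x,l}}{g_1}+r^{(l)}(x)=Z(k_{x,l})+o_P(m^{l/2+1/4}n^{-1/2}).
\]
We have $\hat h-h=\phi g_1+\phi g_2$. By part (a), $\phi g_2$ and its derivative are $o_P(n^{-1/2})$. When $l=1$, the extra term $\phi'(x)g_1(x)=O_P(m^{1/4}n^{-1/2})$ is also negligible. Therefore
\[
\hat h^{(l)}(x)-h^{(l)}(x)=(P_n-P)\frac{\phi(x)k_{x,l}}{u_Q}+o_P(m^{l/2+1/4}n^{-1/2}).
\]

It remains to show that the squared $L^2(h)$ distance between $\phi(x)k_{x,l}/u_Q$ and $S_n^{(l)}(x-\cdot)$ is $o(m^{l+1/2})$. Fix $\epsilon$, and let $\kappa_K$ be as in Lemma \ref{lem:exp}(d). Up to a squared error $O(\epsilon)m^{l+1/2}$, that lemma lets us replace the first function by
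\[
y\mapsto\kappa_K^{(l)}(x-y)\,u_Q(x)/u_Q(y).
\]
The ratio is bounded and continuous, it equals one at $y=x$, and the kernel concentrates there. So the ratio can be dropped. By Plancherel's identity, replacing $\kappa_K$ with $S_n$ costs a further $O(\epsilon)m^{l+1/2}$. Letting $\epsilon\to0$ proves \eqref{eq:linear}.

The function $S_n^{(l)}(x-\cdot)^2$ has integral $m^{l+1/2}/\{(2l+1)\pi\}$ and concentrates at $x$. Also $|PS_n^{(l)}(x-\cdot)|\le\int|\xi|^le^{-\xi^2/2}\dd\xi$. This gives the stated variances, and shows that correlations between different points vanish. At a single point, integration by parts gives $\int S_n(x-y)S_n'(x-y)h(y)\dd y=O(\sqrt m)=o(m)$, so that correlation vanishes too. The summands are bounded by $m$, and Lindeberg's theorem completes the proof of the theorem.

The corollary follows from Slutsky's lemma and the identity
\[
\hat\delta-\delta=\frac{\hat h'-h'}{\hat h}-\frac{h'(\hat h-h)}{h\hat h},
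\]
in which the second term is $O_P(m^{1/4}n^{-1/2})$ at $x$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:smooth}}

\begin{proof}
The function $u:=su_Q$ lies in $H^1(\phi)$, so $\|u-\Pi_Tu\|\le Cm^{-1/2}$ by Lemma \ref{lem:exp}(a). We have
\[
\int\psi\dd(\hat Q-Q)=\ip ug=\ip{\Pi_Tu}{g_1}+\ip{u-\Pi_Tu}{r}+\int_{|\theta|>\Lambda}\psi\dd\hat Q .
\]
We apply Proposition \ref{prop} to each term. By part (b), the first term is $Z(\Pi_Tu)+o_P(n^{-1/2})=Z(u)+o_P(n^{-1/2})$, and $Z(u)=(P_n-P)s$. By part (c), the second is $O_P(m^{-0.08}n^{-1/2})$. The third is $o_P(n^{-1/2})$ by part (a), since $|\psi|\le(\log n)^C$ at the atoms of $\hat Q$.
\end{proof}

\section{Auxiliary results}\label{sec:aux}

\subsection{Auxiliary lemmas}\label{sec:auxlem}

The first lemma contains Markov and Jackson inequalities for the weight $w$. Such inequalities, and the Christoffel function asymptotics that Lemma \ref{lem:exp}(c,d) extends to exponential sums, are classical for exponential weights \citep{LL}. We give direct proofs.

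\begin{lemma}\label{lem:poly}
Let $N\ge1$, $p\in\cP_N$ and $U\in H^1(\phi)$.
\begin{itemize}
\item[(a)] $\|p'\|\le(1+o(1))\sqrt N\|p\|$ as $N\to\infty$.
\item[(b)] $\dist(U,\cP_N)\le CN^{-1/2}(\|U\|+\|U'\|)$.
\item[(c)] $\int p^2h\le e^{2M\sqrt N}\|p\|_\phi^2$ and $\|p\|_\phi\le e^{M\sqrt N}\|p\|$.
\end{itemize}
\end{lemma}

Let $\cE$ be the space of entire functions of exponential type that are real on $\R$.

\begin{lemma}\label{lem:exp}
The following hold uniformly over multisets $T$ of $K\ge K_0$ points in $[-M,M]$, with limits taken as $K\to\infty$.
\begin{itemize}
\item[(a)] For $U\in H^1(\phi)$, $\dist(U,V_T)\le CK^{-1/2}(\|U\|+\|U'\|)$. For smooth $U$ with bounded derivatives and any integer $J\ge1$,
\begin{align}\label{eq:high}
\dist(U,V_T)\le CN_-^{-J}\|\cN^JU\|_\phi+Ce^{-\sqrt K}\|U\|_\phi,
\end{align}
where $C$ does not depend on $J$.
\item[(b)] For $a\in[-M,M]$ and $u\in\cE$ there is $\mathcal I_au\in\cE$, not depending on $T$, with $(\partial-a)\mathcal I_au=u$ and $\dist(\mathcal I_au,V_T)\le CK^{-1/2}\|u\|$. Moreover, for all $\theta\in\R$,
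\[
\|\rho_\theta^{T\cup\{a\}}\|\le CK^{-1/2}|\theta-a|\,\|\rho_\theta^T\|.
\]
\item[(c)] For $v\in V_T$ and $l\in\{0,1\}$, we have $\|v'\|\le(1+o(1))\sqrt K\|v\|$ and, locally uniformly in $x$,
\[
|v^{(l)}(x)|^2\le(1+o(1))\frac{K^{l+1/2}\|v\|^2}{(2l+1)\pi w(x)} .
\]
Also $|v(z)|\le CK^{1/4}e^{2\sqrt K|z|}\|v\|$ for all complex $z$.
\item[(d)] Fix $\epsilon\in(0,1/4)$. Let $\hat\kappa$ be smooth and even, with values in $[0,1]$, equal to one on $[-1+2\epsilon,1-2\epsilon]$ and zero outside $[-1+\epsilon,1-\epsilon]$. Put $\kappa_K(t):=(2\pi)^{-1}\int e^{i\xi t}\hat\kappa(\xi/\sqrt K)\dd\xi$. Then, for $l\in\{0,1\}$, the representer $k_{x,l}\in V_T$ of $v\mapsto v^{(l)}(x)$ satisfies
\[
\big\|k_{x,l}-\kappa_K^{(l)}(x-\cdot)/w(x)\big\|^2\le(C\epsilon+o(1))K^{l+1/2}.
\]
\end{itemize}
\end{lemma}

\begin{lemma}\label{lem:pos}
Let $T$ consist of distinct points. If each of $\theta,\theta'\notin T$ has an even number of points of $T$ to its right, then $\ip{\rho_\theta^T}{\rho_{\theta'}^T}\ge0$.
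\end{lemma}

\begin{lemma}\label{lem:dim}
Let $T$ consist of $K=(1+o(1))m$ distinct points in $[-M,M]$. For large $n$ there is a subspace $\cS$ of dimension at most $m^{0.84}$ such that $\dist(\rho_\theta^T,\cS)\le e^{-\sqrt m}\|\rho_\theta^T\|$ for all $|\theta|\le\Lambda$.
\end{lemma}

\begin{lemma}[Linearization]\label{lem:lin}
Let $N_1:=\lceil\log n/\sqrt{\log\log m}\rceil$. W.h.p., the following hold simultaneously for all $u\in\cU$.
\begin{itemize}
\item[(a)] There is $p\in\cP_{N_1}$ with $\|u-p\|\le n^{-10}$ and $|Z(u-p)|\le Cn^{-10}$.
\item[(b)] $|Z(u)|+|\ip ug|\le n^{-1/2}(\log n)^2\|u\|_*$.
\item[(c)] $|L(u)-Z(u)+\ip ug|\le n^{-0.55}\|u\|_*$.
\end{itemize}
\end{lemma}

\subsection{Proofs of lemmas}

\begin{proof}[Proof of Lemma \ref{lem:rough}]
Part (a) follows from Gaussian tail bounds.

For (b), round the atoms of $\hat Q$ to multiples of $n^{-3}$, round its weights up to multiples of $n^{-3}$, and renormalize. The resulting density $f$ satisfies $f(X_i)\ge(1-2n^{-2})\hat h(X_i)$ for all $i$, and $d_H^2(f,\hat h)\le n^{-2}$. As $\hat Q$ has at most $C\log n$ atoms, $f$ belongs to a deterministic family of size $\exp(C\log^2n)$. For each member of this family, $\E\prod_i\sqrt{f/h}(X_i)\le\exp\{-nd_H^2(f,h)/2\}$. Markov's inequality and a union bound show that, w.h.p., every member satisfies
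\[
nP_n\log(f/h)+nd_H^2(f,h)\le C(\log n)^2 .
\]
Since $P_n\log(\hat h/h)\ge0$, part (b) follows.

For (c), the inequality $1-t\le-\log t$ gives
\[
\int D\dd Q=P_n(1-h/\hat h)\le P_n\log(\hat h/h)\le C(\log n)^2/n .
\]
The function $1-D$ is the Gaussian convolution of a positive measure, and it is at most one on $\R$. Hence $|1-D(z)|\le e^{|z|^2/2}$ for complex $z$. Let $N=\lceil\log n\rceil$. Cauchy's estimate on the circle of radius $\sqrt N$ shows that the degree-$N$ Taylor polynomial approximates $D$ on $[-M,M]$ within $(C/\sqrt N)^N\le n^{-2}$. Suppose that $D^*:=\max_\Theta D\ge1/n$ is attained at $\theta_0$. Markov's inequality for polynomials, applied on the interval of $\Theta$ containing $\theta_0$, gives $D\ge D^*/2$ on $\Theta\cap[\theta_0-c/N^2,\theta_0+c/N^2]$. Since $D\ge0$, Assumption \ref{ass} yields $\int D\dd Q\ge cD^*N^{-2\gamma}$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:poly}]
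Let $\pi_j$ be the orthonormal polynomials of $w$, and let $\beta_N$ be the norm of $\partial$ on $\cP_N$. By \eqref{eq:W} and integration by parts,
\[
\ip{\pi_i'}{\pi_j'}=\ip{\pi_i}{\cN\pi_j}+B_{ij},\qquad B_{ij}:=\ip{\pi_i}{\delta\pi_j'}.
\]
Also $\cN\pi_j-j\pi_j\in\cP_{j-1}$. So for a polynomial $U=\sum_jU_j\pi_j$,
\begin{align}\label{eq:number}
\|U'\|^2=\sum_jjU_j^2+\sum_jB_{jj}U_j^2+2\sum_{i>j}B_{ij}U_iU_j .
\end{align}
The matrix $(B_{ij})_{i\ge0,\,j\le N}$ has operator norm at most $M\beta_N$. Triangular truncation of a matrix with $N+1$ columns multiplies its norm by at most $C\log(N+2)$ \citep{KP}. Hence $\beta_N^2\le N+C\beta_N\log(N+2)$, which proves (a).

For (b), note that $B_{i0}=0$. The columns $2^k\le j<2^{k+1}$ contribute at most $C(k+1)2^{k/2}\sum_{i\ge2^k}U_i^2$ in absolute value to the last two sums in \eqref{eq:number}. The total over $k$ is at most
\[
C\sum_i\sqrt i\,\log(i+2)U_i^2\le\frac12\sum_iiU_i^2+C\|U\|^2 .
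\]
Thus $\sum_jjU_j^2\le2\|U'\|^2+C\|U\|^2$. This gives (b) for polynomials, which are dense in $H^1(\phi)$.

For (c), the bound $\|p'\|_\phi\le\sqrt N\|p\|_\phi$ and Taylor's formula give $\|p(\cdot+\theta)\|_\phi\le e^{|\theta|\sqrt N}\|p\|_\phi$. Integrating the square against $Q$ proves the first claim. The second follows from $\|p\|_\phi^2\le\|p\|(\int p^2h)^{1/2}$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:key}]
Write $\omega_T(\theta)=\sum_j\omega_j\theta^j$, so that $|\omega_{K-i}|\le\binom KiM^i$.

(a) Let $q:=\sum_j\omega_jH_j$. Then $\int e_\theta q\phi=\omega_T(\theta)$, and the functional $u\mapsto\int uq\phi$ vanishes on $V_T$. Its norm on $L^2(w)$ is $(\int q^2h)^{1/2}\le e^{M\sqrt K}\|q\|_\phi$. Finally,
\[
\|q\|_\phi^2\le\sum_i\binom Ki^2M^{2i}(K-i)!\le K!\sum_i\frac{(KM^2)^i}{i!^2}\le K!\,e^{2M\sqrt K}.
\]

(b) Interpolate $\theta\mapsto e_\theta$ at the points of $T$, with multiplicities. The interpolant is a polynomial in $\theta$ with coefficients in $V_T$. The error is
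\[
E(\theta)=\omega_T(\theta)\sum_{i\ge0}\frac{\zeta_i\,H_{K+i}}{(K+i)!},\qquad\text{where}\quad\sum_i\zeta_iz^i=\frac1{1-\theta z}\prod_{t\in T}\frac1{1-tz}.
\]
For complex $\theta$ with $|\theta|\le\sqrt K-1$, Cauchy's estimate on $|z|=K^{-1/2}$ gives $|\zeta_i|\le K^{i/2}e^{C\sqrt K}$. Since $\sum_iK^i/(K+i)!\le CK/K!$, we obtain
\begin{align}\label{eq:E}
\|E(\theta)\|_\phi\le e^{C\sqrt K}|\omega_T(\theta)|/\sqrt{K!}.
\end{align}

(c) Put $\varrho:=\sqrt K/2$. We use $\sqrt e/2<0.83$ and the inequality $j!/i!\ge(j/e)^{j-i}$ for $i\le j$.

For $j<K$, the polynomial $H_j=\partial_\theta^je_\theta|_{\theta=0}$ differs from an element of $V_T$ by $E^{(j)}(0)$. By \eqref{eq:E} and Cauchy's estimate on $|\theta|=\varrho$,
\[
\|E^{(j)}(0)\|_\phi/\sqrt{j!}\le e^{C\sqrt K}\varrho^{K-j}\sqrt{j!/K!}\le e^{C\sqrt K}(0.83)^{K-j}.
\]
Expand $p\in\cP_{N_-}$ in Hermite polynomials and apply Lemma \ref{lem:poly}(c). This gives $\dist(p,V_T)\le\exp(C\sqrt K-cK^{0.6})\|p\|$, which proves the first claim.

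Now let $v\in V_T$, and put $v_j:=\int vH_j\phi=\int v^{(j)}\phi$. For $j\ge K$, let $\sum_{i<K}c_{ji}\theta^i$ be the remainder of $\theta^j$ on division by $\omega_T$. Since $\omega_T(\partial)v=0$, we have $v_j=\sum_{i<K}c_{ji}v_i$. By Hermite's interpolation formula,
\[
|c_{ji}|=\Big|\frac1{2\pi}\oint_{|z|=\varrho}\frac{z^j\sum_{k>i}\omega_kz^{k-i-1}}{\omega_T(z)}\dd z\Big|\le\varrho^{j-i}\Big(\frac{\varrho+M}{\varrho-M}\Big)^K\le\varrho^{j-i}e^{C\sqrt K}.
\]
Hence $|v_j|/\sqrt{j!}\le e^{C\sqrt K}(0.83)^{j-K}\|v\|_\phi$. The Hermite truncation $p$ of $v$ at degree $N_+$ therefore satisfies
\[
\|v-p\|_\phi+\|v'-p'\|_\phi\le\exp(-cK^{0.6})\|v\|_\phi .
\]
Applying Lemma \ref{lem:poly}(c) to $p$ now gives $\|v\|_\phi\le e^{C\sqrt K}\|v\|$, and the second claim follows.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:exp}]
(a) Approximate $U$ by an element of $\cP_{N_-}$, and then apply Lemma \ref{lem:key}(c). For the first bound use Lemma \ref{lem:poly}(b). For \eqref{eq:high} use the Hermite truncation of $U$.

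(b) By \eqref{eq:W}, the weight $e^{2ay}w(y)$ has a potential with second derivative at least one. It therefore satisfies the Poincar\'e inequality with constant one \citep{BL}. So $e^{-ay}u(y)$ has a primitive $F$ with $\|e^{ay}F\|\le\|u\|$. Put $\mathcal I_au:=e^{ay}F$. Its derivative has norm at most $(1+M)\|u\|$, and part (a) gives the first claim.

For the second, let $U:=\mathcal I_a\{(\theta-a)\rho_\theta^T\}$. Then $(\partial-a)(U-e_\theta)\in V_T$, so $U-e_\theta\in V_{T\cup\{a\}}$. Hence $\|\rho_\theta^{T\cup\{a\}}\|=\dist(U,V_{T\cup\{a\}})$, and the first claim applies.

(c) The bound on $\|v'\|$ follows from Lemmas \ref{lem:key}(c) and \ref{lem:poly}(a). It can be iterated, since $V_T$ is invariant under $\partial$. Fix an integer $J\ge2$ and $\eta\in(0,1)$. Take a smooth cutoff $0\le\chi\le1$ that equals one near $x$ and is supported where $w\ge w(x)/(1+\eta)$. By Leibniz's rule, the Fourier transform of $F:=\chi v$ satisfies
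\[
\frac1{2\pi}\int\{1+\eta(\xi^2/K)^J\}|\hat F(\xi)|^2\dd\xi\le\{(1+\eta)^2+o(1)\}\frac{\|v\|^2}{w(x)} .
\]
By Fourier inversion and Cauchy--Schwarz, $|v^{(l)}(x)|^2$ is at most the right side multiplied by
\[
\frac1{2\pi}\int\frac{\xi^{2l}\dd\xi}{1+\eta(\xi^2/K)^J}=K^{l+1/2}\Big\{\frac1{(2l+1)\pi}+o_J(1)\Big\},
\]
where $o_J(1)\to0$ as $J\to\infty$. Letting $J\to\infty$ and then $\eta\to0$ proves the pointwise bound. In particular, $|v^{(j)}(0)|\le CK^{1/4}(2\sqrt K)^j\|v\|$ for all $j$. Summing the Taylor series gives the last claim.

(d) Let $U:=\kappa_K^{(l)}(x-\cdot)/w(x)$, so that $\|U\|\asymp K^{l/2+1/4}$. The Fourier transform of $U$ is supported in $|\xi|\le(1-\epsilon)\sqrt K$. The operator $\cN^J$ equals $(-1)^J\partial^{2J}$ plus lower-order terms with polynomial coefficients. Hence, for fixed $J$,
\[
\|\cN^JU\|_\phi\le\{C(1-\epsilon)^{2J}+o(1)\}K^J\|U\|,
\]
with $C$ independent of $J$. As $J$ is arbitrary, \eqref{eq:high} shows that $F:=U-\Pi_TU$ has $\|F\|=o(\|U\|)$. By part (c), $\|F^{(j)}\|\le CK^{j/2}\|U\|$ for $j\le2$. The Gagliardo--Nirenberg inequality near $x$ then gives $F^{(l)}(x)=o(K^{l+1/2})$, so that $\ip{k_{x,l}}U=U^{(l)}(x)+o(K^{l+1/2})$. Bounding $\|k_{x,l}\|^2$ by part (c), we obtain
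\[
\|k_{x,l}-U\|^2\le\frac{K^{l+1/2}}{\pi w(x)}\Big\{\int_0^1\xi^{2l}\big(1-2\hat\kappa(\xi)+\hat\kappa(\xi)^2\big)\dd\xi+o(1)\Big\}.
\]
The integral is at most $2\epsilon$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:deloc}]
We drop the index $T$ and write $k_x:=k_{x,0}$. All bounds below are locally uniform in $x$.

\medskip\noindent{\bf Step 1: approximate dilation invariance.} Let $\bar t$ be the mean of $T$. We claim that
\begin{align}\label{eq:leak}
\dist\big(y(\partial-\bar t)v,\,V\big)\le C\|v\|\qquad(v\in V).
\end{align}
Let $U:=\mathcal I_{\bar t}v$. By Lemma \ref{lem:exp}(b), for each $t\in T$ there is $v_t\in V_{T\setminus\{t\}}$ with $\|U-v_t\|\le CK^{-1/2}\|v\|$. Then $F_t:=\mathcal I_t(U-v_t)$ satisfies $\dist(F_t,V)\le CK^{-1}\|v\|$. With $\omega_t(z):=\omega(z)/(z-t)$, we also have $\omega(\partial)F_t=\omega_t(\partial)U$. Now use the polynomial identity
\[
\omega'(z)(z-\bar t)^2=K(z-\bar t)\omega(z)+\sum_{t\in T}(t-\bar t)^2\omega_t(z),
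\]
together with $\omega(\partial)v=0$ and $\omega(\partial)(yf)=y\,\omega(\partial)f+\omega'(\partial)f$. They give
\[
\omega(\partial)\{y(\partial-\bar t)v\}=\omega'(\partial)(\partial-\bar t)^2U=\omega(\partial)\sum_{t\in T}(t-\bar t)^2F_t .
\]
So $y(\partial-\bar t)v-\sum_t(t-\bar t)^2F_t\in V$. The sum has $K$ terms, and \eqref{eq:leak} follows.

\medskip\noindent{\bf Step 2: localization of the reproducing kernel.} We show that
\begin{align}\label{eq:local}
\|(y-x)k_x\|\le CK^{1/4}.
\end{align}
The argument adapts the integration by parts used for Freud polynomials (cf.\ \citealp{BC}). Put $f:=(y-x)(\partial-\bar t)k_x$. Since $W''\ge1$,
\begin{align*}
\|(y-x)k_x\|^2&\le\int(y-x)\{W'(y)-W'(x)\}k_x^2w\\
&=\|k_x\|^2+2\ip{k_x}f+\{2\bar t-W'(x)\}\ip{k_x}{(y-x)k_x}.
\end{align*}
As $f(x)=0$, we have $\ip{k_x}f=-(f-\Pi f)(x)$. The function $f-\Pi f$ belongs to the space obtained by doubling every point of $T$. By \eqref{eq:leak}, its norm is at most $C\|k_x\|$. Lemma \ref{lem:exp}(c) thus gives $\|k_x\|\le CK^{1/4}$ and $|\ip{k_x}f|\le CK^{1/2}$. Hence $\|(y-x)k_x\|^2\le CK^{1/2}+CK^{1/4}\|(y-x)k_x\|$, which proves \eqref{eq:local}.

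\medskip\noindent{\bf Step 3: a differential equation for the residual.} The sign condition on $\nu$ implies that
\begin{align}\label{eq:uncond}
\Big\|\int a(\theta)\rho_\theta\dd\nu\Big\|\le\|R\|\qquad\text{whenever }|a|\le1 .
\end{align}
Since $(\partial-\theta)e_\theta=0$, the function $v_\theta:=\rho_\theta'-\theta\rho_\theta$ lies in $V$. Since $\rho_\theta\perp V$, integration by parts gives
\[
v_\theta(x')=\ip{\rho_\theta'}{k_{x'}}=\ip{\rho_\theta}{\{W'-W'(x')\}k_{x'}}.
\]
Combining this with \eqref{eq:W}, \eqref{eq:local} and \eqref{eq:uncond}, we get
\begin{align}\label{eq:v}
\Big|\int a(\theta)v_\theta(x')\dd\nu\Big|\le CK^{1/4}\|R\|\qquad(|a|\le1,\ |x'-x|\le1).
\end{align}

Let $\ell:=K^{-0.49}$, and let $\chi(y):=\ell^{-1}\chi_0((y-x)/\ell)$, where $\chi_0$ is a smooth even probability density supported in $[-1,1]$. Integrate the identity
\[
\rho_\theta(y)=e^{\theta(y-x)}\rho_\theta(x)+\int_x^ye^{\theta(y-x')}v_\theta(x')\dd x'
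\]
against $\chi$. With $A_\theta:=\int\chi(y)e^{\theta(y-x)}\dd y\ge1$, this gives
\[
\rho_\theta(x)=A_\theta^{-1}\ip{\rho_\theta}{\chi/w}-\int_{x-\ell}^{x+\ell}\eta_\theta(x')v_\theta(x')\dd x' .
\]
For $x'>x$ the kernel is $\eta_\theta(x')=A_\theta^{-1}\int_{y>x'}\chi(y)e^{\theta(y-x')}\dd y$. In this integral $e^{\theta(y-x')}\le e^{\theta(y-x)}$ if $\theta\ge0$, and $e^{\theta(y-x')}\le1$ otherwise. So $|\eta_\theta(x')|\le1$, and the case $x'<x$ is symmetric.

We have $\|\cN^J(\chi/w)\|_\phi\le C_J\ell^{-2J-1/2}$, so \eqref{eq:high} with a large fixed $J$ gives $\dist(\chi/w,V)\le K^{-1}$. By \eqref{eq:uncond} and \eqref{eq:v}, for every $|a|\le1$,
\[
\Big|\int a(\theta)\rho_\theta(x)\dd\nu\Big|\le\big(K^{-1}+C\ell K^{1/4}\big)\|R\|\le CK^{-0.24}\|R\|.
\]
Taking $a=1$ bounds $R(x)$. Taking $a(\theta)=\theta/A$, and using \eqref{eq:v} once more, bounds $R'(x)=\int\{\theta\rho_\theta(x)+v_\theta(x)\}\dd\nu$.
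\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:pos}]
By the Schur complement formula, $\ip{\rho_\theta^T}{\rho_{\theta'}^T}$ is a positive multiple of $\det[\ip{e_a}{e_b}]$, with rows indexed by $(T,\theta)$ and columns by $(T,\theta')$. Sorting either list uses an even permutation. After sorting, the determinant equals
\[
\int_{y_0<\cdots<y_K}\det[e_{a_i}(y_j)]\det[e_{b_i}(y_j)]\prod_jw(y_j)\dd y .
\]
This is positive because the kernel $e^{\theta y}$ is strictly totally positive \citep{Karlin}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:dim}]
First let $|\theta|\le\sqrt K-K^{0.3}$. Add $j:=\lceil K^{0.8}\rceil$ fixed points of $[-M,M]$ to $T$, obtaining $T'$. Lemma \ref{lem:key}(a,b) gives
\[
\|\rho_\theta^{T'}\|\le e^{C\sqrt K}\Big(\frac{|\theta|+M}{\sqrt K}\Big)^j\|\rho_\theta^T\|\le\exp(-K^{0.6}/4)\|\rho_\theta^T\|.
\]
So the orthogonal complement of $V_T$ in $V_{T'}$, which has dimension $j$, serves for this range.

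Now let $\sqrt K-K^{0.3}<|\theta|\le\Lambda$. Enlarge $T$ to $K':=\max(K,\lceil\theta^2\rceil)$ points, which can only reduce the residual. Write $|\theta|=\sqrt{K'}-b$, so that $0\le b\le K^{0.3}$. By Lemma \ref{lem:key}(a), Stirling's formula and $\log(1-t)\ge-t-t^2$ for $0\le t\le1/2$,
\begin{align}\label{eq:lowerfar}
\|\rho_\theta^T\|\ge e^{-C\sqrt{K'}}\frac{(|\theta|-M)^{K'}}{\sqrt{K'!}}\ge\exp\Big\{\frac{\theta^2}2-C\sqrt{K'}-C(b+M)^2\Big\}\ge\exp\Big(\frac{\theta^2}2-CK^{0.6}\Big).
\end{align}
Let $q:=\lceil K^{2/3}\rceil$. Choose $O(\Lambda/\sqrt q)$ centers $a$ such that each $\theta\in[-\Lambda,\Lambda]$ can be written as $a+t$ with $|t|\le\sqrt q/4$. The map $(\mathcal T_af)(y):=e^{ay-a^2}f(y-2a)$ is an isometry of $L^2(\phi)$, and $e_\theta=e^{(\theta^2-t^2)/2}\mathcal T_ae_t$. Truncating the Hermite series of $e_t$ at degree $q$ gives
\[
\dist(e_\theta,\mathcal T_a\cP_q)\le Ce^{\theta^2/2}\Big(\sum_{i>q}\frac{t^{2i}}{i!}\Big)^{1/2}\le Ce^{\theta^2/2-q/2}.
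\]
By \eqref{eq:lowerfar}, this is at most $e^{-\sqrt m}\|\rho_\theta^T\|$. So the image of $\sum_a\mathcal T_a\cP_q$ under ${\rm Id}-\Pi_T$ serves for this range. The total dimension is $j+O(\Lambda\sqrt q)=m^{5/6+o(1)}$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:lin}]
Let $B:=[-10\sqrt{\log n},10\sqrt{\log n}]$.

\medskip\noindent{\bf Step 1: polynomial approximation.} By Cauchy's estimate, the $j$th Taylor coefficient of $u\in\cU$ is at most $n(e\Lambda/j)^j$. Both $\Lambda\sqrt{\log n}/N_1$ and $\Lambda/\sqrt{N_1}$ are at most $(\log m)^{-1/6+o(1)}$, and $\|y^j\|_\phi\le j^{j/2}$. Also $N_1\log\log m/\log n\to\infty$. So the degree-$N_1$ Taylor polynomial $p$ satisfies $\|u-p\|\le n^{-10}$, and $|u-p|+|u'-p'|\le n^{-10}$ on $B$. All observations lie in $B$ and $\phi/h\le C$, so (a) follows. By \eqref{eq:chi}, $\|Z\|_{\cP_{N_1}}\le n^{-1/2}\log n$ w.h.p., and hence $|Z(u)|\le2n^{-1/2}(\log n)\|u\|_*$.

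Put $s:=u/u_Q$. Then
\[
Ps^2=\|u\|^2,\qquad Z(u)=(P_n-P)s,\qquad\ip ug=\int s(\hat h-h),\qquad L(u)=P_n(sh/\hat h)-Ps .
\]
Apply Lemma \ref{lem:exp}(c) to $p$ and $p'$, which lie in $V_T$ when $T$ consists of $N_1+1$ zeros. As $N_1=o(\log n)$, we obtain, uniformly over $u\in\cU$,
\begin{align}\label{eq:sup}
\sup_B(|s|+|s'|)\le n^{o(1)}\|u\|_* .
\end{align}

\medskip\noindent{\bf Step 2: the tails.} By Lemma \ref{lem:rough}(a) and the definition of $\cU$, $\int_{B^c}|s|(h+\hat h)\le n^{-20}$. Let $\Omega:=\{y:y^2\le1.2\log n\}$. Both $\sup_{\Omega^c}h$ and $P(\Omega^c)$ are at most $n^{-0.6+o(1)}$. Hence, w.h.p., $P_n(\Omega^c)\le n^{-0.59}$ and
\[
\int_{\Omega^c}\hat h\le2P(\Omega^c)+2d_H^2(\hat h,h)\le n^{-0.59}.
\]
Summing \eqref{eq:KKT} over the integers $|\theta|\le2\sqrt{\log n}+1$ gives $P_n(1/\hat h)\le C\sqrt{\log n}$. Therefore $P_n(1_{\Omega^c}h/\hat h)\le n^{-0.59}$. By \eqref{eq:sup}, the region $\Omega^c$ contributes at most $n^{-0.58}\|u\|_*$ to each of $Z(u)$, $\ip ug$ and $L(u)$.

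\medskip\noindent{\bf Step 3: the bulk.} The function $\lambda:=\log(\hat h/h)$ satisfies $|\lambda'|\le C\sqrt{\log n}$ and $|\lambda''|\le C\log n$ on $\R$, because these are differences of posterior means and of posterior variances. Within distance two of $\Omega$ we have $h\ge n^{-0.6-o(1)}$. If $\min(|\lambda|,1)=t$ at a point within distance one of $\Omega$, then $|\lambda|\ge t/2$ on an interval of length $ct/\sqrt{\log n}$. Thus $d_H^2(\hat h,h)\ge t^3n^{-0.6-o(1)}$, and Lemma \ref{lem:rough}(b) gives $t\le n^{-0.13}$. Interpolating with the bound on $\lambda''$ gives $|\lambda'|\le n^{-0.06}$ on $\Omega$.

In particular $\hat h\asymp h$ on $\Omega$, so $|\int_\Omega s(\hat h-h)|\le C\|u\|\,d_H(\hat h,h)$. This completes (b).

With $q:=1-h/\hat h$, the contribution of $\Omega$ to $L(u)-Z(u)+\ip ug$ is exactly
\[
-(P_n-P)(sq1_\Omega)+\int_\Omega s\,\frac{(\hat h-h)^2}{\hat h}.
\]
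By \eqref{eq:sup}, the integral is at most $n^{-1+o(1)}\|u\|_*$ in absolute value, and $sq1_\Omega$ has total variation at most $n^{-0.06+o(1)}\|u\|_*$. The Kolmogorov distance between $P_n$ and $P$ is at most $n^{-1/2}\log n$ w.h.p. Integration by parts therefore bounds the first term by $n^{-0.56+o(1)}\|u\|_*$, which proves (c).
\end{proof}

\begin{thebibliography}{99}

\bibitem[Bonan and Clark(1990)]{BC}
Bonan, S.~S. and Clark, D.~S. (1990). Estimates of the Hermite and the Freud polynomials. {\it Journal of Approximation Theory}, 63:210--224.

\bibitem[Brascamp and Lieb(1976)]{BL}
Brascamp, H.~J. and Lieb, E.~H. (1976). On extensions of the Brunn--Minkowski and Pr\'ekopa--Leindler theorems, including inequalities for log concave functions, and with an application to the diffusion equation. {\it Journal of Functional Analysis}, 22:366--389.

\bibitem[Chen and Wu(2026)]{CW}
Chen, J. and Wu, Y. (2026). Sharp regret--Hellinger bounds for Gaussian empirical Bayes via polynomial approximation. arXiv:2605.02070.

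\bibitem[Ghosal and van der Vaart(2001)]{GV}
Ghosal, S. and van der Vaart, A.~W. (2001). Entropies and rates of convergence for maximum likelihood and Bayes estimation for mixtures of normal densities. {\it Annals of Statistics}, 29:1233--1263.

\bibitem[Goreinov and Tyrtyshnikov(2001)]{GT}
Goreinov, S.~A. and Tyrtyshnikov, E.~E. (2001). The maximal-volume concept in approximation by low-rank matrices. {\it Contemporary Mathematics}, 280:47--51.

\bibitem[Han et al.(2021)]{HMS}
Han, F., Miao, Z., and Shen, Y. (2021). Nonparametric mixture MLEs under Gaussian-smoothed optimal transport distance. arXiv preprint, December 2021.

\bibitem[Hundrieser and Manole(2026)]{HM}
Hundrieser, S. and Manole, T. (2026). Minimax optimality of the NPMLE for Gaussian mixtures in Hellinger distance. arXiv:2610.30109.

\bibitem[Ignatiadis and Wager(2022)]{IW}
Ignatiadis, N. and Wager, S. (2022). Confidence intervals for nonparametric empirical Bayes analysis. {\it Journal of the American Statistical Association}, 117:1149--1166.

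\bibitem[Jiang and Zhang(2009)]{JZ}
Jiang, W. and Zhang, C.-H. (2009). General maximum likelihood empirical Bayes estimation of normal means. {\it Annals of Statistics}, 37:1647--1684.

\bibitem[Karlin(1968)]{Karlin}
Karlin, S. (1968). {\it Total Positivity}. Stanford University Press.

\bibitem[Kiefer and Wolfowitz(1956)]{KW}
Kiefer, J. and Wolfowitz, J. (1956). Consistency of the maximum likelihood estimator in the presence of infinitely many incidental parameters. {\it Annals of Mathematical Statistics}, 27:887--906.

\bibitem[Kim(2014)]{Kim}
Kim, A.~K.~H. (2014). Minimax bounds for estimation of normal mixtures. {\it Bernoulli}, 20:1802--1818.

\bibitem[Kwapie\'n and Pe{\l}czy\'nski(1970)]{KP}
Kwapie\'n, S. and Pe{\l}czy\'nski, A. (1970). The main triangle projection in matrix spaces and its applications. {\it Studia Mathematica}, 34:43--68.

\bibitem[Lambert and Tierney(1984)]{LT}
Lambert, D. and Tierney, L. (1984). Asymptotic properties of maximum likelihood estimates in the mixed Poisson model. {\it Annals of Statistics}, 12:1388--1399.

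\bibitem[Levin and Lubinsky(2001)]{LL}
Levin, E. and Lubinsky, D.~S. (2001). {\it Orthogonal Polynomials for Exponential Weights}. Springer.

\bibitem[Lindsay(1995)]{Lindsay}
Lindsay, B.~G. (1995). {\it Mixture Models: Theory, Geometry and Applications}. Institute of Mathematical Statistics.

\bibitem[Polyanskiy and Wu(2020)]{PW}
Polyanskiy, Y. and Wu, Y. (2020). Self-regularizing property of nonparametric maximum likelihood estimator in mixture models. arXiv:2008.08244.

\bibitem[van de Geer(1997)]{vdG}
van de Geer, S. (1997). Asymptotic normality in mixture models. {\it ESAIM: Probability and Statistics}, 1:17--33.

\bibitem[Wang and Li(2026)]{WL}
Wang, X. and Li, Z. (2026). Sharp Hellinger risk of the multivariate Gaussian NPMLE. arXiv:2611.31728.

\bibitem[Zhang(2009)]{Zhang}
Zhang, C.-H. (2009). Generalized maximum likelihood estimation of normal mixture densities. {\it Statistica Sinica}, 19:1297--1318.

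\bibitem[Zhang and Volgushev(2026)]{ZV}
Zhang, Y. and Volgushev, S. (2026). Adaptivity of the NPMLE to finitely discrete mixing distributions in Gaussian/Poisson mixtures. arXiv:2604.12087.

\end{thebibliography}

\end{document}
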